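# Explicit Non-Malleable Codes Achieve the Split-State Capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cheraghchi and Guruswami proved in 2013 that the capacity of non-malleable coding in the two-state split-state model is 1/2. Their code is random and takes exponential time, and the best explicit codes have rate 1/3. We construct explicit, polynomial-time, unconditionally secure codes of rate 1/2 − δ with error $2^{-\Omega(\delta^2 n)}$. More generally, we attain the capacity 1 − α for every partition of the codeword into states, where α is the relative size of the largest state. We also obtain information-theoretic non-malleable threshold secret sharing of rate 1 − o(1). These results follow from one theorem: every sharing scheme whose individual shares are uniform can be made non-malleable at a small additive cost in share length.

## 1. Introduction

### 1.1 Definitions

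Logarithms are binary, and addition of bit strings is XOR. We write $X\approx_\varepsilon Y$ if the statistical distance $\mathrm{SD}(X,Y)$ is at most $\varepsilon$. The letter $U$ denotes a fresh uniform string of the appropriate length.

A *sharing scheme* for $p\ge2$ parties consists of:

- a randomized map Share from $k$-bit messages to $p$ shares;
- a family of *authorized* sets $T\subseteq[p]$, each of size at least 2;
- deterministic maps $\mathrm{Rec}_T$, with values in $\{0,1\}^k\cup\{\bot\}$, that always recover $m$ from the shares of $\mathrm{Share}(m)$ indexed by $T$.

The scheme is *1-uniform* if, for every message, each single share is a uniform bit string.

The scheme is *$\varepsilon$-non-malleable* [DPW10, GK18] if the following holds. For every authorized $T$ and all length-preserving functions $f_1,\dots,f_p$, there is a distribution $\mathcal D$ on $\{0,1\}^k\cup\{\bot,\mathsf{same}\}$ such that, for every message $m$ and $(c_1,\dots,c_p)\leftarrow\mathrm{Share}(m)$,
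$$\mathrm{Rec}_T\big((f_i(c_i))_{i\in T}\big)\approx_\varepsilon \mathrm{copy}(\mathcal D,m).$$
Here copy replaces $\mathsf{same}$ by $m$. The functions $f_i$ are computationally unrestricted.

A *$p$-state non-malleable code* is the case where only $[p]$ is authorized. Its rate is $k/n$, where $n$ is the total length. The code is *strong* if the following variable is $\varepsilon$-close to a distribution independent of $m$: it equals $\mathsf{same}$ when the codeword is unchanged, and the decoder's output otherwise. *Explicit* means that encoding and decoding are uniform algorithms running in time $\mathrm{poly}(n,\log(1/\varepsilon))$, with no setup or shared randomness.

### 1.2 Previous results

Cheraghchi and Guruswami [CG14a] showed that the capacity is $1-\alpha$ when the largest state has $\alpha n$ bits. A random code approaches this rate. Conversely, a code of rate $1-\alpha+\delta$ has error at least $\delta/(16\alpha)$, once $\delta$ exceeds a constant multiple of $(\log n)/n$. Attaining the capacity explicitly has remained open.

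**Two states.** Explicit codes were given for one-bit messages in [DKO13] and with polynomially small rate in [ADL14]. Constant rate was reached with constant error in [Li19], with negligible error in [AO20], and with error $2^{-\Omega(k)}$ in [Li23]. The best rate is **1/3**, due to Aggarwal, Kanukurthi, Obbattu, Obremski and Sekar [AKOOS22], with error $2^{-\Omega(k/\log^3k)}$. See [Bod26, Table 2] for a recent comparison.

**More states.** Rate 1/3 was obtained earlier for four states [KOS17] and three states [KOS18, GMW18]. I know of no better explicit rate for any constant number of states. Rate $1-o(1)$ is known when every state is a single bit [CG14b].

**Secret sharing.** The shortest known shares for information-theoretic non-malleable threshold sharing have length about $4k$ [CKOS22].

### 1.3 New results

Throughout, $0<\varepsilon\le1/2$, and $C$ and all implied constants are absolute.

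**Theorem 1 (compiler).** Take a 1-uniform sharing scheme for $p$ parties with share lengths $a_i\le a$, and let $\lambda=\log(pa/\varepsilon)$. There is an $\varepsilon$-non-malleable scheme with the same messages and authorized sets, whose $i$-th share has length at most $a_i+r$, where
$$r=O\Big(\min\big\{\sqrt{pa\lambda}+p\lambda,\ \ p\lambda^C\big\}\Big).$$
Its algorithms make one call to the original algorithms and take $\mathrm{poly}(p,a,\lambda)$ additional time. The new shares of any coalition can be sampled exactly from its original shares, so privacy is preserved.

**Theorem 2 (codes at capacity).** Partition $n$ bit positions into $p\ge2$ states, the largest of size $n_{\max}$. Let $\lambda=\log(n/\varepsilon)$.

1. There is an explicit strong $\varepsilon$-non-malleable code for this partition with
$$k\ \ge\ n-n_{\max}-O\Big(p\cdot\min\big\{\sqrt{pn\lambda}+p\lambda,\ p\lambda^C\big\}\Big).$$
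2. There is an absolute constant $c_0>0$ such that, for any number of states and any $\delta\in(0,1)$ with $\lambda\le c_0\delta^5n$, there is such a code of rate at least $1-n_{\max}/n-\delta$.

For two equal states, part 1 gives **rate $1/2-\delta$ with error $2^{-\Omega(\delta^2n)}$**, for every fixed $\delta$ and large $n$. It also gives $k=n/2-\mathrm{polylog}(n)$ with the negligible error $n^{-\log n}$. For $p$ equal states the rate approaches $1-1/p$. All these rates match the converse of [CG14a].

**Theorem 3 (rate-one secret sharing).** For every threshold between 2 and $p$, there is an explicit, perfectly private, $\varepsilon$-non-malleable threshold scheme for $k$-bit secrets with shares of length $k+O(\sqrt{pk\lambda}+p\lambda)$, where $\lambda=\log(pk/\varepsilon)$.

Shares of length $k$ are necessary even without non-malleability.

### 1.4 The idea

This subsection is informal. We use the architecture of [KOS17, KOS18, AKOOS22]: a short key is stored non-malleably, and is used to mask and authenticate the long data. Applying an extractor to each share follows [CKOS22].

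The hard case is an adversary who replaces the key by an unrelated one. For two states, the decoder then outputs something like $u_1'+u_2'$, where each $u_i'$ is a long function of state $i$. The rate-1/3 analysis treats one of these strings as leaked, which costs $k$ extra bits.

We avoid this cost by making the decoder verify a short tag $h(u_1',u_2')$. We choose $h$ to be unpredictable on *every* pair of independent sources that each have a little entropy. The field norm of $u_1'+u_2'$ is such a function. There are then two cases.

- Suppose both $u_1'$ and $u_2'$ have a little entropy. They keep it when we condition on the original shares, because the original key is independent of the new one. After this conditioning they are independent, so the check fails.
- Otherwise, one of them has a short description. The output then depends only on one state and a short leak from the other, and these reveal nothing about the message.

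So a long string never has to be treated as leakage. A forerunner of the check is the affine-evasive set of [ADL14]. Exposing the short tampered strings before the long ones is a proof technique also used in [AKOOS22, Bod26].

## 2. Results used from the literature

All functions below are computable in polynomial time.

**(T1) Norm graphs [KRS96].** Let $N:\mathbb F_{q^d}\to\mathbb F_q$ be the norm. For distinct $x_1,\dots,x_d\in\mathbb F_{q^d}$ and any $t_1,\dots,t_d\in\mathbb F_q$, at most $d!$ elements $y$ satisfy $N(x_j+y)=t_j$ for all $j$.

**(T2) Strong seeded extractors [GUV09].** There is a constant $C_0$ with the following property. For $g\ge C_0\log(1/\eta)$ there is a function $\mathrm{Ext}$ with a $4g$-bit input, a seed of at most $C_0\log(g/\eta)$ bits, and a $g$-bit output. If $W$ has min-entropy at least $2g$ and $S$ is an independent uniform seed, then $(S,\mathrm{Ext}(W,S))\approx_\eta(S,U)$.

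**(T3) Small-bias generators [AGHP92].** For $g\ge2\log(M/\beta)+2$ there is a map $G:\{0,1\}^g\to\{0,1\}^M$ such that every nontrivial character of $G(U)$ has expectation at most $\beta$ in absolute value.

**(T4) Two-source non-malleable extractors [Li23].** There is a constant $c\in(0,1/10]$ with the following property. For all large $\nu$ and every output length at most $c\nu$, there is a function $\mathrm{nm}$ on pairs of $\nu$-bit strings satisfying
$$\big(\mathrm{nm}(X_1,X_2),\,\mathrm{nm}(f_1(X_1),f_2(X_2))\big)\approx_{2^{-c\nu}}\big(U,\,\mathrm{nm}(f_1(X_1),f_2(X_2))\big).$$
This holds whenever $X_1,X_2$ are independent with min-entropy at least $0.9\nu$, and at least one of $f_1,f_2$ has no fixed point.

**(T5) Two-source condensers [BCDT19].** For $a\ge\kappa_0\ge\mathrm{polylog}(a/\eta)$, there is a function on pairs of $a$-bit strings with at most $\kappa_0$ output bits and the following property. On independent sources of min-entropy at least $\kappa_0$, its output is $\eta$-close to having min-entropy $\kappa_0-O(\log(1/\eta))$.

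Result (T5) is needed only for the bounds involving $\lambda^C$.

## 3. Three ingredients

Fix $p,a,\varepsilon,\lambda$ as in Theorem 1. Let $\eta$ be the largest power of two with $\eta\le\varepsilon/(40p^2)$, so that $\log(1/\eta)=O(\lambda)$. The key length is $\mu=3\lceil C_1\lambda\rceil$, where $C_1\ge1$ is a large absolute constant fixed in §3.3. In particular, $p^22^{-\mu}\le\eta$.

### 3.1 The pair check

**Lemma 4.** There are integers $\rho,\kappa_0$ and an explicit $h:\{0,1\}^a\times\{0,1\}^a\to\{0,1\}^\rho$ such that
$$\Pr[h(X,Y)=t]\le\eta$$
for all $t$ and all independent $X,Y$ of min-entropy at least $\kappa_0$. Moreover,
$$p\rho+\kappa_0=O\big(\min\{\sqrt{pa\lambda}+p\lambda,\ p\lambda^C\}\big).$$

*Proof.* Put $d=\lceil\sqrt{pa/\lambda}\rceil$, $\rho=\lceil a/d\rceil$, $q=2^\rho$ and $\kappa_0=d\lceil\log(d/\eta)\rceil$. Embed $\{0,1\}^a$ in $\mathbb F_{q^d}$ and let $h(x,y)=N(x+y)$.

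Let $X_1,\dots,X_d$ be independent copies of $X$. By Jensen's inequality,
$$\Pr[h(X,Y)=t]^d\le\Pr[\,N(X_j+Y)=t\text{ for all }j\,]\le\Big(\tbinom d2+d!\Big)2^{-\kappa_0}\le d^d2^{-\kappa_0}\le\eta^d.$$
In the second inequality, the term $\binom d2$ accounts for a repetition among the $X_j$, and the term $d!$ comes from (T1). These parameters give the first bound.

For the second bound, use (T5) with error $\eta/2$. Take $\kappa_0=\lambda^{O(1)}$ large enough that the output is $\eta/2$-close to having min-entropy $\log(2/\eta)$. If this $\kappa_0$ exceeds $a$, the requirement is vacuous and a constant $h$ will do. Use whichever construction is better. ∎

Given shares $u_1,\dots,u_p$, we extend them as follows. For each pair $i<j$, independently choose $t_{ij},t_{ji}\in\{0,1\}^\rho$ uniformly subject to
$$t_{ij}+t_{ji}=h(u_i,u_j).\tag{1}$$
Inputs to $h$ are padded with zeros to length $a$. The *extended share* is $v_i=(u_i,(t_{ij})_{j\ne i})$. If the original scheme is 1-uniform, then each single $v_i$ is uniform for every message. Set
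$$\kappa=\kappa_0+p\rho+\log(1/\eta).$$

**Lemma 5.** Let $\omega_i,\omega_j$ be nonnegative measures of total mass at most 1 on the possible values of $v_i$ and $v_j$. Suppose every point has mass at most $2^{-\kappa}$. Then the pairs satisfying (1) have $\omega_i\times\omega_j$-measure at most $3\eta$.

*Proof.* The values of $t_{ij}$ whose $\omega_i$-mass is below $\eta2^{-\rho}$ contribute at most $\eta$ in total. The same holds for $t_{ji}$. Conditioned on any other value of $t_{ij}$, each value of $u_i$ has probability at most
$$\frac{2^{(p-2)\rho}\,2^{-\kappa}}{\eta2^{-\rho}}\le2^{-\kappa_0},$$
and likewise for $j$. By Lemma 4, these remaining values contribute at most $\eta$. ∎

### 3.2 Sharing a short key

Take $\mathrm{nm}$ from (T4) with $\nu=\lceil(10\mu+3)/c\rceil$ and output length $3\mu$. For arbitrary functions $f_1,f_2$, define
$$\mathrm{nm}^*(x_1,x_2)=\begin{cases}\mathsf{same}&\text{if }f_1(x_1)=x_1\text{ and }f_2(x_2)=x_2,\\ \mathrm{nm}(f_1(x_1),f_2(x_2))&\text{otherwise.}\end{cases}$$
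A *view* is a function of $(x_1,x_2)$ of the form $(\mathrm{nm}^*,\chi(x_1),x_2)$ or $(\mathrm{nm}^*,x_1,\chi(x_2))$. Here $f_1,f_2$ are arbitrary and $\chi$ takes at most $2^{3\mu}$ values.

The next lemma is a variant of the standard fact that low-error two-source extractors are strong (compare [Li17]).

**Lemma 6.** Let $X_1,X_2$ be independent and uniform, and let $Z=\mathrm{nm}(X_1,X_2)$. For any family of views $W_z$ indexed by $z\in\{0,1\}^{3\mu}$,
$$(Z,W_Z(X_1,X_2))\approx_{2^{-\mu}}(U,W_U(X_1,X_2)).$$

*Proof.* Fix $z$, and with it the functions $f_1,f_2,\chi$ defining $W_z$. Fix a possible value $z^*$ of $\mathrm{nm}^*$, and put
$$Q=\mathbf 1[\mathrm{nm}^*=z^*]\big(\mathbf 1[\mathrm{nm}=z]-2^{-3\mu}\big).$$

We claim that $|\mathbb E[\mathbf 1_{A\times B}\,Q]|\le4\cdot2^{-c\nu}$ for every rectangle $A\times B$. Split $A$ and $B$ into fixed and non-fixed points of $f_1$ and $f_2$, giving four subrectangles. A subrectangle with a side of density below $2^{-\nu/10}$ contributes at most $2^{-c\nu}$.

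On any other subrectangle, (T4) gives $(\mathrm{nm},\mathrm{nm}^*)\approx_{2^{-c\nu}}(U,\mathrm{nm}^*)$. Indeed, if both sides consist of fixed points, then $\mathrm{nm}^*$ is constant and we use only the first marginal of (T4). Otherwise one function has no fixed point on its side, and we can redefine it outside that side to have none at all. This proves the claim.

Suppose $W_z$ has the first form; the second is symmetric. Fix a value $x$ of $\chi$. Splitting the values of $X_2$ by the sign of the inner expectation gives
$$\mathbb E_{X_2}\big|\mathbb E_{X_1}[\mathbf 1[\chi(X_1)=x]\,Q]\big|\le8\cdot2^{-c\nu}.$$
The statistical distance is half the sum of these quantities over $z,z^*,x$. It is therefore at most $2^{9\mu+3-c\nu}\le2^{-\mu}$. ∎

For $Z=(z_1,z_2,z_3)\in\mathbb F_{2^\mu}^3$ and $K\in\mathbb F_{2^\mu}$, define
$$\mathrm{lock}(Z,K)=\big(K+z_1,\ z_2(K+z_1)+z_3\big).$$
Let $\mathrm{unlock}(Z,(b_1,b_2))$ equal $b_1+z_1$ if $b_2=z_2b_1+z_3$, and $\bot$ otherwise.

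**Key sharing.** Choose $K\in\{0,1\}^\mu$ uniformly. For each pair $e=\{i<j\}$, choose independent uniform $x_{ij},x_{ji}\in\{0,1\}^\nu$, and set
$$Z_e=\mathrm{nm}(x_{ij},x_{ji}),\qquad B_e=\mathrm{lock}(Z_e,K).$$
Party $i$ stores $(x_{ij},B_e)$ and party $j$ stores $x_{ji}$. The *record* of $e$ is $R_e=(x_{ij},B_e,x_{ji})$. It yields the key through
$$\mathrm{Key}(R_e)=\mathrm{unlock}(\mathrm{nm}(x_{ij},x_{ji}),B_e).$$
Let $\ell_i$ be everything that party $i$ stores. Its length is at most $L:=p(\nu+2\mu)=O(p\mu)$.

**Lemma 7.** Fix a pair $e$. Replace each $\ell_j$ by an arbitrary function $\ell_j'$ of $\ell_j$, and let $R_e'$ be the resulting record. Define
$$K^*=\begin{cases}\mathsf{same}&\text{if }R'_e=R_e,\\ \mathrm{Key}(R'_e)&\text{otherwise.}\end{cases}\tag{2}$$
Then $(K,\ell_i,K^*)\approx_\eta(U,\ell_i,K^*)$ for every party $i$.

*Proof.* Say $e=\{1,2\}$. Let $Z^*=\mathsf{same}$ if $x_{12},x_{21}$ are both unchanged, and $Z^*=\mathrm{nm}(x'_{12},x'_{21})$ otherwise. Then
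$$K^*=\begin{cases}\mathsf{same}&\text{if }Z^*=\mathsf{same},\ B_e'=B_e,\\ \mathrm{unlock}(Z_e,B_e')&\text{if }Z^*=\mathsf{same},\ B'_e\ne B_e,\\ \mathrm{unlock}(Z^*,B'_e)&\text{otherwise.}\end{cases}\tag{3}$$

One pair $e'$ at a time, we replace $Z_{e'}$ by an independent uniform string, both in the definition of $B_{e'}$ and in (3). We claim that each replacement changes the law of $(K,\ell_i,K^*)$ by at most $2^{-\mu}$.

Fix $K$ and the randomness of all pairs other than $e'$. By Lemma 6, it suffices to show the following: when a fixed value $z$ is used for $Z_{e'}$, the pair $(\ell_i,K^*)$ is determined by a view of the two strings belonging to $e'$.

- Suppose $e'\ne e$. One member of $e'$ lies outside $e$, so $K^*$ depends on at most one of the two strings. It takes at most $2^\mu+2$ values. Also $\ell_i$ depends on at most one of the two strings. Hence both are determined by a view.
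- Suppose $e'=e$. Then $(x_{12}',B_e')$ is a function of $x_{12}$, and $x'_{21}$ is a function of $x_{21}$. If $i=2$, use the view $(Z^*,B_e',x_{21})$. Otherwise use the view $(Z^*,x_{12},0)$.

After all replacements, write $Z_e=(z_1,z_2,z_3)$. For each $K$, the map $Z_e\mapsto(z_2,B_e)$ is a bijection, and the other $B_{e'}$ are independent and uniform. So $(K,z_2)$ is uniform and independent of $(\ell_1,\dots,\ell_p)$.

In the second case of (3), write $B_e=(b_1,b_2)$ and $B_e'=(b_1',b_2')$. Unlocking succeeds only if $b_2'+b_2=z_2(b_1'+b_1)$, which has probability at most $2^{-\mu}$. If we replace the outcome in that case by $\bot$, then $K^*$ becomes a function of $(\ell_1,\dots,\ell_p)$.

Hence the original triple is within $(\binom p2+1)2^{-\mu}\le\eta/2$ of a triple whose first entry is uniform and independent of the other two. The triangle inequality finishes the proof. ∎

### 3.3 Wrapping a share

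Parse a key as $K=(s,\zeta,b)$, with three parts of $\mu/3$ bits, and write $\sigma=(s,\zeta)$. Let $M\le a+p\rho$ be the length of the extended share to be wrapped. Put
$$\Delta=L+\kappa+2+2\log(1/\eta),\qquad g=C_2(\Delta+\mu).$$

Since $\log M=O(\lambda)$, we can choose the absolute integer $C_2$ so that $g\ge\Delta+\log(1/\eta)$, (T2) applies, and (T3) supplies $G:\{0,1\}^g\to\{0,1\}^{M+\mu/3}$ with bias $\beta=\eta2^{-\Delta}$. We also require
$$\mu/3\ge C_0\log(g/\eta),\qquad \mu/3\ge\log\big((M+4g)/\eta\big).\tag{4}$$
Both right-hand sides are $O(\lambda+\log\mu)$, with constants independent of $C_1$. So (4) holds once $C_1$ is large enough. In particular $s$ can serve as a seed for Ext, ignoring any surplus bits.

A *wrapped share* is a string $y=(z,\tau,w)\in\{0,1\}^M\times\mathbb F_{2^{\mu/3}}\times\{0,1\}^{4g}$. Cut $(z,w)$ into field elements $x_1,\dots,x_J$, padding with zeros, and put $P_{z,w}(\zeta)=\sum_{j=1}^Jx_j\zeta^j$. Define
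$$F_\sigma(y)=\big(z,\ \tau+P_{z,w}(\zeta)\big)+G(\mathrm{Ext}(w,s))\ \in\ \{0,1\}^M\times\{0,1\}^{\mu/3}.$$
This combines polynomial authentication with the high-entropy extractor design of [GW97, RVW00].

For fixed $\sigma$ and $w$, the map $(z,\tau)\mapsto F_\sigma(y)$ is an efficiently invertible bijection. So all fibers of $F_\sigma$ have the same size. We can sample uniformly from a fiber by choosing $w$ uniformly and solving for $(z,\tau)$.

Define $\mathrm{Open}_K(y)=v$ if $F_\sigma(y)=(v,b)$. If the second component of $F_\sigma(y)$ is not $b$, set $\mathrm{Open}_K(y)=\bot$.

**Lemma 8.** Let $\sigma$ be uniform.

(a) For fixed $y\ne y'$, the second components of $F_\sigma(y)$ and $F_\sigma(y')$ agree with probability at most $\eta$.

(b) If $Y$ is independent of $\sigma$ and uniform on a set of density at least $2^{-\Delta}$, then $(\sigma,F_\sigma(Y))\approx_{3\eta}(\sigma,U)$.

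*Proof.* (a) If $(z,w)=(z',w')$, then $\tau\ne\tau'$ and the components differ. Otherwise fix $s$. Agreement is then a nonconstant polynomial equation in $\zeta$ of degree at most $J\le M+4g$, and (4) gives the bound.

(b) Fix $\zeta$. Let $M'=M+\mu/3$, let $V=(z,\tau+P_{z,w}(\zeta))$ evaluated at $Y$, and let $W$ be the last part of $Y$. Then $(V,W)$ is a bijective image of $Y$, so it is uniform on a set of density at least $2^{-\Delta}$.

The values of $V$ with probability below $\eta2^{-M'}$ have total mass at most $\eta$. Given any other value, $W$ has min-entropy at least $4g-\Delta-\log(1/\eta)\ge2g$. By (T2),
$$(s,V,\mathrm{Ext}(W,s))\approx_{2\eta}(s,V,U).$$
Finally, $V$ has collision probability at most $2^{\Delta-M'}$. By Parseval and Cauchy–Schwarz, $V+G(U)$ is within $\frac12\beta2^{\Delta/2}\le\eta$ of uniform. ∎

For a nonempty set $A$ of wrapped shares and a function $\phi$ on $A$, define
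$$\mathrm{disc}_{A,\phi}(\sigma,o)=\mathrm{SD}\Big(\phi\big(\mathrm{Unif}(A\cap F_\sigma^{-1}(o))\big),\ \phi\big(\mathrm{Unif}(A)\big)\Big).$$
If the intersection is empty, set this quantity to 1.

**Lemma 9.** Suppose $A$ has density at least $2^{-\Delta_1}$, $\phi$ takes at most $2^{\Delta_2}$ values, and $\Delta_1+\Delta_2+\log(1/\eta)\le\Delta$. Then $\mathbb E\,\mathrm{disc}_{A,\phi}(\sigma,o)\le7\eta$ for independent uniform $\sigma$ and $o$.

*Proof.* Let $Y$ be uniform on $A$. Consider three laws:

- $P$ is the law of $(\sigma,F_\sigma(Y),\phi(Y))$.
- $Q$ is the law of $(\sigma,U,\phi(Y))$.
- $P'$ picks $(\sigma,o)$ uniformly and appends $\phi$ of a uniform element of $A\cap F_\sigma^{-1}(o)$, or a new symbol if that set is empty.

The values of $\phi(Y)$ with probability below $\eta2^{-\Delta_2}$ have total mass at most $\eta$. Conditioned on any other value, Lemma 8(b) applies. So $\mathrm{SD}(P,Q)\le4\eta$.

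The laws $P$ and $P'$ generate their third entry from the first two in the same way. So $\mathrm{SD}(P,P')\le3\eta$ by Lemma 8(b). The expectation to be bounded equals $\mathrm{SD}(P',Q)$. ∎

## 4. The construction

**To share a message $m$:**

1. Sample $(u_1,\dots,u_p)\leftarrow\mathrm{Share}(m)$ and form the extended shares $v_i$ (§3.1).
2. Independently sample the key $K=(\sigma,b)$ and its shares $\ell_i$ (§3.2).
3. For each $i$, independently choose $y_i$ uniformly in $F_\sigma^{-1}(v_i,b)$, using the map $F$ for the length of $v_i$.
4. Give $(y_i,\ell_i)$ to party $i$.

**To reconstruct from an authorized set $T$:** let $e$ consist of the two smallest members of $T$. Output $\bot$ if any step below fails.

1. Compute $K=\mathrm{Key}(R_e)$.
2. Compute $v_i=\mathrm{Open}_K(y_i)$ for all $i\in T$.
3. Verify (1) for all $i<j$ in $T$.
4. Output $\mathrm{Rec}_T((u_i)_{i\in T})$.

Correctness and efficiency are immediate. Share $i$ grows by
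$$(p-1)\rho+\mu/3+4g+|\ell_i|=O(p\rho+\kappa_0+p\lambda)$$
bits, which by Lemma 4 is the bound in Theorem 1. This overhead depends only on $i,p,a,\varepsilon$.

For privacy, fix a coalition. The tags of pairs inside the coalition can be sampled from its original shares. For a pair with exactly one member in the coalition, that member's tag is uniform and independent. Steps 2 and 3 of sharing need no further information about $m$. So the coalition can sample its new shares exactly from its original ones.

## 5. Proof of non-malleability

Fix an authorized set $T$, its pair $e$, and tampering functions, written as
$$y_i'=f_i^y(y_i,\ell_i),\qquad \ell_i'=f_i^\ell(y_i,\ell_i).$$
Let $O_m=\mathsf{same}$ if $R_e'=R_e$ and $y_i'=y_i$ for all $i\in T$. Otherwise let $O_m$ be the result of reconstruction from the tampered shares. Reconstruction always outputs $\mathrm{copy}(O_m,m)$, so Theorem 1 follows from the next proposition.

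**Proposition 10.** There is a distribution $\mathcal D$, independent of $m$, such that $O_m\approx_{\varepsilon/2}\mathcal D$ for every $m$.

Fix $m$, and write $v=(v_i)_{i\in[p]}$ and $\ell=(\ell_i)_{i\in[p]}$. We compare two experiments.

- The **real** experiment shares $m$ and then tampers.
- The **reference** experiment is identical, except that the $y_i$ are uniform and independent of one another and of $(K,\ell,v)$.

In both experiments, $v$ is independent of $(K,\ell)$, each single $v_i$ is uniform, and $K^*$ is defined by (2).

### Step 1. The tampered key shares

Let $H_1=(K,\ell,v,(\ell_i')_{i\in T})$. We claim that
$$H_1^{\rm real}\approx_{8p\eta}H_1^{\rm ref}.\tag{5}$$

The triple $(K,\ell,v)$ has the same law in both experiments, and given this triple the $\ell_i'$ are independent. The distance between the two conditional laws of $\ell_i'$ is $\mathrm{disc}_{A,\phi}(\sigma,(v_i,b))$, where $A$ is the whole space and $\phi=f_i^\ell(\cdot,\ell_i)$. This $\phi$ takes at most $2^L$ values.

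By Lemma 7, at a cost of $\eta$ we may treat $K$ as uniform and independent of $\ell_i$. Then $(\sigma,(v_i,b))$ is uniform and independent of $\phi$, so Lemma 9 applies. The expected distance is therefore at most $8\eta$. Summing over $i\in T$ proves (5).

For $i\in T$, let
$$A_i=\{y:f_i^\ell(y,\ell_i)=\ell_i'\}.$$
Conditioning on $H_1$ constrains each $y_i$ separately. So in both experiments the $y_i$ are **independent given $H_1$**. In the reference experiment $y_i$ is uniform on $A_i$. In the real experiment it is uniform on $A_i\cap F_\sigma^{-1}(v_i,b)$.

### Step 2. A short summary of each tampered share

For $i\in T$ we define a function $\phi_i$ on $A_i$ that **depends only on $(\ell_i,\ell_i',K^*)$**.

If $K^*=\bot$, let $\phi_i$ be constant. If $K^*=\mathsf{same}$, let $\phi_i(y)$ record whether $f_i^y(y,\ell_i)=y$.

If $K^*$ is a key, put
$$\psi_i(y)=\mathrm{Open}_{K^*}(f_i^y(y,\ell_i)),$$
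and let $\pi_i$ be the law of $\psi_i$ under the uniform distribution on $A_i$. Call a value other than $\bot$ *heavy* if its $\pi_i$-mass exceeds $2^{-\kappa-1}$, and *light* otherwise.

Pack the light values into *buckets* in lexicographic order, closing a bucket as soon as its mass exceeds $2^{-\kappa-1}$. Every bucket then has mass at most $2^{-\kappa}$. Let $\phi_i(y)=\psi_i(y)$ if this value is heavy or $\bot$. Otherwise let $\phi_i(y)$ be the name of its bucket.

In all cases $\phi_i$ takes at most $2^{\kappa+1}+2\le2^{\kappa+2}$ values. Define
$$D_i=\mathrm{disc}_{A_i,\phi_i}(\sigma,(v_i,b)),$$
which is a function of $H_1$. We claim that
$$\mathbb E_{\rm ref}\,D_i\le9\eta.\tag{6}$$

In the reference experiment, the $y_j$ are independent of $(K,\ell)$. Once they are fixed, each $\ell_j'$ is a function of $\ell_j$ alone. Applying Lemma 7 and averaging over the $y_j$ gives
$$(K,\ell_i,\ell_i',K^*)\approx_\eta(U,\ell_i,\ell_i',K^*).$$
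Moreover, $v_i$ is uniform and independent of this tuple. So at a cost of $\eta$ we may treat $(\sigma,(v_i,b))$ as uniform and independent of $(A_i,\phi_i)$.

Since $\ell_i'$ takes at most $2^L$ values, $A_i$ has density at least $\eta2^{-L}$ except with probability $\eta$. When it does, Lemma 9 applies with $\Delta_1=L+\log(1/\eta)$ and $\Delta_2=\kappa+2$. The total is $\eta+\eta+7\eta$, which proves (6).

Let $\Phi_i=\phi_i(y_i)$ and $H_2=(H_1,(\Phi_i)_{i\in T})$. Given $H_1$, the two conditional laws of $(\Phi_i)_{i\in T}$ are product distributions, so they are within $\sum_iD_i$ of each other. (If a value of $H_1$ occurs only in the reference experiment, then some $D_i$ equals 1.) From (5) and (6) we obtain
$$H_2^{\rm real}\approx_{17p\eta}H_2^{\rm ref},\qquad \mathbb E_{\rm real}\min\Big\{1,\sum_{i\in T}D_i\Big\}\le17p\eta.\tag{7}$$

### Step 3. Two unlikely events in the real experiment

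Let $E_1$ be the event that some $i\in T$ has $y_i'\ne y_i$ and $\mathrm{Open}_K(y_i')\ne\bot$.

Fix $i$. At a cost of $\eta$, treat $K$ as uniform and independent of $\ell_i$. Then $(v_i,b)$ is uniform given $(\sigma,\ell_i)$. The fibers of $F_\sigma$ have equal size, so $y_i$ is also uniform given $(\sigma,\ell_i)$. Hence $\sigma$ is independent of $(y_i,y_i')$, and Lemma 8(a) bounds the probability by $\eta$. Summing over $i$,
$$\Pr[E_1]\le2p\eta.\tag{8}$$

Let $E_2$ be the event that $K^*$ is a key and, for some $i<j$ in $T$, the values $\psi_i(y_i)$ and $\psi_j(y_j)$ are both light and satisfy (1).

Condition on a value of $H_1$ for which $K^*$ is a key. The variables $\psi_i(y_i)$ are then independent; call their laws $\omega_i$. By the definition of $D_i$,
$$\sum_{\text{buckets }B}\max\{0,\ \omega_i(B)-\pi_i(B)\}\le D_i.$$

If $\psi_i(y_i)$ lands in a bucket $B$ with $\omega_i(B)>\pi_i(B)$, *mark* party $i$ with probability $1-\pi_i(B)/\omega_i(B)$, using independent coins. Party $i$ is marked with probability at most $D_i$.

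Let $\tilde\omega_i(x)$ be the probability that $\psi_i(y_i)=x$, that $x$ is light, and that $i$ is unmarked. Every bucket has $\tilde\omega_i$-mass at most $2^{-\kappa}$, and hence so does every point. By Lemma 5, a given pair of parties is unmarked, has two light values, and satisfies (1) with probability at most $3\eta$.

Therefore $\Pr[E_2\mid H_1]\le\min\{1,\sum_iD_i\}+3\binom p2\eta$. By (7),
$$\Pr[E_2]\le17p\eta+3\tbinom p2\eta.\tag{9}$$

### Step 4. The simulator

Define a randomized map $\mathrm{Sim}(H_2)$ by the following rules.

1. If $K^*=\bot$, output $\bot$.
2. If $K^*=\mathsf{same}$, output $\mathsf{same}$ when every $\Phi_i$ reports "unchanged", and $\bot$ otherwise.
3. If $K^*$ is a key, and either some $\Phi_i=\bot$ or at least two of the $\Phi_i$ are buckets, output $\bot$.
4. Otherwise, set $v_i'=\Phi_i$ for every $i$ with $\Phi_i$ heavy. At most one index $j\in T$ remains. If there is one, sample $\hat y$ uniformly from
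$$\{y\in A_j:\ F_\sigma(y)=(v_j,b),\ \phi_j(y)=\Phi_j\}\tag{10}$$
and set $v_j'=\psi_j(\hat y)$; output $\bot$ if the set is empty. Then run steps 3 and 4 of reconstruction on $(v_i')_{i\in T}$.

**In the real experiment,** the conditional law of $y_j$ given $H_2$ is exactly uniform on the set (10). So we may couple $\hat y=y_j$. Under this coupling, rules 1 and 4 output $O_m$. Rule 2 outputs $O_m$ unless $E_1$ occurs, and rule 3 does so unless $E_2$ occurs. By (7), (8) and (9),
$$\mathrm{SD}\big(O_m,\mathrm{Sim}(H_2^{\rm ref})\big)\le36p\eta+3\tbinom p2\eta\le20p^2\eta\le\varepsilon/2.$$

**In the reference experiment,** consider the tuple
$$\Gamma=\big(K,\ell,(\ell_i')_{i\in T},(\Phi_i)_{i\in T}\big).$$
It is a function of $(K,\ell)$ and the uniform strings $y_i$. So it is independent of $v$, and its law does not depend on $m$.

The map Sim reads $\Gamma$ and **at most one** extended share $v_j$, whose index $j$ is determined by $\Gamma$. Given $\Gamma$, that share is uniform, whatever $m$ is. Hence the law $\mathcal D$ of $\mathrm{Sim}(H_2^{\rm ref})$ does not depend on $m$. This proves Proposition 10 and Theorem 1. ∎

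**Efficient simulation.** Proposition 10 gives $O_m\approx_\varepsilon O_{0^k}$ for all $m$. The variable $O_{0^k}$ can be sampled efficiently with oracle access to the tampering functions. So the simulator can also be taken to be efficient, as [DPW10] requires.

## 6. Proofs of Theorems 2 and 3

**Proof of Theorem 2, part 1.** For a code, the only authorized set consists of all parties, so the decoder reads only one record $R_e$. Delete the other records. Proposition 10 still holds, because any attack on the shortened shares is an attack on the full shares that ignores the deleted data. Now $O_m=\mathsf{same}$ exactly when the whole codeword is unchanged, so the code is strong.

Let the state lengths be $n_1,\dots,n_p$. Let $r$ be the bound of Theorem 1 for $p$ parties and $a=n$; it also bounds the overhead for fewer parties.

Fill every state of length at most $r$ with zeros, and let the decoder reject if any such state is nonzero. A tampering function on such a state either always leaves it unchanged or always causes rejection, so these states do not affect security. If fewer than two states remain, then $n-n_{\max}\le pr$ and there is nothing to prove.

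Otherwise, apply the compiler to the remaining states. For each of them, let $a_i\ge1$ be $n_i$ minus its exact overhead. Let $j$ be an index maximizing $a_j$. We use the following base scheme:

- The message is $(m_i)_{i\ne j}$, with $m_i\in\{0,1\}^{a_i}$.
- The share $u_j$ is uniform in $\{0,1\}^{a_j}$.
- For $i\ne j$, the share $u_i$ is $m_i$ plus the first $a_i$ bits of $u_j$.

This scheme is 1-uniform, and the shares together determine the message. Its message length is
$$k=\sum_ia_i-a_j\ge n-n_{\max}-pr.$$
Since $p\le n$, we have $\log(pn/\varepsilon)=O(\log(n/\varepsilon))$, and part 1 follows.

**Proof of part 2.** While there are two states each shorter than $\delta n/4$, merge them. Merging only enlarges the class of tampering functions. At the end there are at most $4/\delta+1$ states, and each has length at most $\max\{n_{\max},\delta n/2\}$. Part 1 gives
$$k\ge n-n_{\max}-\delta n/2-O\big(\delta^{-3/2}\sqrt{n\lambda}+\delta^{-2}\lambda\big).$$
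If $\lambda\le c_0\delta^5n$ and $c_0$ is small enough, the last term is at most $\delta n/2$. ∎

**Proof of Theorem 3.** Use Shamir's scheme [Sha79] over $\mathbb F_{2^a}$, with $a=\max\{k,\lceil\log(p+1)\rceil\}$. It is perfectly private, and it is 1-uniform for every threshold of at least 2. Apply Theorem 1. ∎

The same argument applies to every $\mathbb F_2$-linear secret sharing scheme in which no single party learns anything, for any access structure. In such a scheme each share is uniform on a fixed subspace, so writing it in a basis of that subspace makes the scheme 1-uniform.

**A remaining question.** For two states, the random codes of [CG14a] have $k=n/2-O(\log(n/\varepsilon))$. Our explicit codes have $k=n/2-\mathrm{polylog}(n/\varepsilon)$. Matching this lower-order term explicitly remains open.
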